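# Bulk universality for discrete β-ensembles and the Jack–Plancherel measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta=2\theta>0$ we construct a β-analogue of the discrete sine process, as the unique Gibbs measure of a lattice log-gas. We prove that it is the bulk local limit of discrete β-ensembles with general potentials, both at a fixed index and at a fixed position. We also prove that it is the bulk local limit of Jack–Plancherel random partitions. This extends the bulk theorem of Borodin, Okounkov and Olshanski to every value of the Jack parameter.

## 1. Introduction

Fix $\theta>0$ and put
$$Q(y)=\frac{\Gamma(y+1)\Gamma(y+\theta)}{\Gamma(y)\Gamma(y+1-\theta)},\qquad y\ge\theta .$$
A *configuration* is a sequence $x_i=h_i+\theta i+\sigma$, where the *heights* $h_i$ are nondecreasing integers and $\sigma$ is a real offset. Its *gaps* are $g_i=h_{i+1}-h_i$. The *discrete β-ensemble* [BGG] with weight $w_N\ge0$ and offset $\sigma_N$ is the probability measure
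$$\mathbb P_N(x_1,\dots,x_N)=\frac1{Z_N}\prod_{i<j}Q(x_j-x_i)\prod_i w_N(x_i).$$

Dunkl and Gorin [DG] studied the Heckman–Polychronakos operators with the aim of answering, for such Jack-type systems, the asymptotic questions of random matrix theory. We answer the question of the local limit in the bulk.

### Previous results

* For $\theta=1$ the models are determinantal and the bulk limit is the discrete sine process. See [BOO, J] for the Plancherel measure and [BKMM] for analytic weights. For $\theta=\frac12,2$ there are Pfaffian formulas for certain weights [BS].
* For general $\theta$, laws of large numbers and global fluctuations are known [BGG, BoGG, DF]. Guionnet and Huang [GH] proved rigidity, and edge universality for $\beta\ge1$. For recent edge results see [X, HXX].
* For continuous β-ensembles the bulk limit was constructed in [VV, KS], and its universality was proved in [BEY, EY].

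At the edge the lattice disappears in the limit, so one can compare with continuous ensembles. In the bulk the lattice survives. To my knowledge, for general $\theta$ even the existence of a bulk limit was not known for any of these models.

### Results

Let $0<\rho<1/\theta$ and $m=1/\rho-\theta>0$. Let $\Omega_\rho$ be the set of nondecreasing $h:\mathbb Z\to\mathbb Z$ with
$$h_j=mj+o(|j|^{2/5})\qquad(|j|\to\infty).$$
For $h\in\Omega_\rho$ and a finite interval $\Lambda\subset\mathbb Z$, consider the finitely many nondecreasing integer sequences $\omega$ equal to $h$ outside $\Lambda$. Let $\gamma_\Lambda(\cdot\,|h)$ be the $K\to\infty$ limit of the probability measures on this set proportional to
$$\prod_{-K\le i<j\le K}Q\big(\omega_j-\omega_i+\theta(j-i)\big).$$
The limit exists by Section 2. A *Gibbs measure on* $\Omega_\rho$ is a law on gap sequences of elements of $\Omega_\rho$ that is preserved by resampling with every $\gamma_\Lambda$. Stationarity is not assumed.

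**Theorem 1.** *For every $\theta>0$ and $\rho\in(0,1/\theta)$ there is exactly one Gibbs measure $\mu_{\theta,\rho}$ on $\Omega_\rho$. It is stationary, reflection invariant and tail trivial.*

Let $\mathbb G$ be the closure of $\mathbb Z+\theta\mathbb Z$ in $\mathbb R$. Let $\Xi_{\theta,\rho}$ be the stationary point process on $\mathbb G$ whose Palm distribution has spacings $\theta+g_j$ with $g\sim\mu_{\theta,\rho}$. Explicitly, bias $\mu_{\theta,\rho}$ by $\theta+g_0$ and take $-x_0$ uniform on $\mathbb G\cap[0,\theta+g_0)$.

We make two assumptions, as $N\to\infty$ along any sequence.

**(H1)** The measures $\frac1N\sum_i\delta_{x_i/N}$ converge weakly in probability to a deterministic probability measure $\varrho(s)\,ds$.

**(H2)** On an open interval $I$, the functions $\psi_N(s)=\log\frac{w_N(Ns+1)}{w_N(Ns)}$ are well defined, bounded and Lipschitz, uniformly in $N$.

A *bulk point* is a Lebesgue point $s_0\in I$ of $\varrho$ with $0<\varrho(s_0)<1/\theta$.

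**Theorem 2 (universality).** *Assume (H1) and (H2). Let $s_0$ be a bulk point and $\rho=\varrho(s_0)$.*

*(a) If $k_N/N\to\int_{-\infty}^{s_0}\varrho$, then $(g_{k_N+j})_{j\in\mathbb Z}$ converges to $\mu_{\theta,\rho}$ in finite-dimensional distributions.*

*(b) If $u_N\in\sigma_N+\mathbb G$ and $u_N/N\to s_0$, then $\{x_i-u_N\}$ converges in law to $\Xi_{\theta,\rho}$ in the vague topology.*

For example, let $w_N(y)=e^{-NV(y/N)}$ with $y/N$ restricted to a compact interval and $V\in C^2$. Then (H1) is the law of large numbers of [BGG], and (H2) is immediate. We need no analyticity, convexity, one-cut or off-criticality assumption, and we do not average over the index or the position.

The Jack–Plancherel measure on partitions $\lambda$ of $n$ is
$$\mathsf J_n(\lambda)=\frac{n!\,\theta^n}{\prod_{\square\in\lambda}(a+\theta l+\theta)(a+\theta l+1)},$$
where $a$ and $l$ are the arm and leg of the box.

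**Theorem 3.** *Let $\lambda\sim\mathsf J_n$, $t\in(-2,2)$ and $\rho(t)=\frac1{\pi\theta}\arccos\frac t2$.*

*(a) If $i_n/\sqrt{\theta n}\to\int_t^2\rho(s)\,ds$, then $(\lambda_{i_n+j}-\lambda_{i_n+j+1})_{j\in\mathbb Z}$ converges to $\mu_{\theta,\rho(t)}$.*

*(b) If $u_n\in\mathbb G$ and $u_n/\sqrt{\theta n}\to t$, then $\{\lambda_i-\theta i-u_n\}$ converges to $\Xi_{\theta,\rho(t)}$.*

For $\theta=1$, part (b) and [BOO] identify $\Xi_{1,\rho}$ with the discrete sine process. For general $\theta$ the limit is characterized by Theorem 1. We do not obtain closed formulas for its correlation functions.

### Method

The outline is local law, Gibbs property, stationarity, uniqueness. The same outline was carried out for the continuous log-gas in [DHLM, EHL, CL].

On the lattice there is a further obstacle. Convexity can only bring two Gibbs measures within one unit of height of each other. Moreover, integer heights with inverse-square interactions can localize at low temperature [FZ]. We show that an exact conservation law forces delocalization for every $\theta$. A coupling inspired by Sheffield's cluster swapping [S] then removes the last unit.

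The local law uses the summation by parts behind the Nekrasov equations [BGG], closed on its own second moment in the spirit of [BMP]. Delocalization is a Mermin–Wagner argument. The convexity step uses an entropy inequality whose one-dimensional form is in [GRST]; we include a proof.

## 2. Identities

Write $x+e_j$ for $x$ with particle $j$ moved by $+1$, and $\nabla_jG(x)=G(x+e_j)-G(x)$. The ratio
$$\frac{Q(y+1)}{Q(y)}=\Big(1+\frac\theta y\Big)\Big(1-\frac\theta{y+1}\Big)^{-1}\tag{2.1}$$
is strictly decreasing. For $U=-\log Q$ and $y\ge\theta$ we therefore have
$$0<U(y+2)-2U(y+1)+U(y)\le Cy^{-2},\qquad |U(y)|\le C\log(2+y).\tag{2.2}$$

### Finite configurations

Put
$$r_i^\pm=\prod_{j\ne i}\Big(1\pm\frac\theta{x_i-x_j}\Big)\ge0,\qquad Y(z)=\prod_j\Big(1+\frac\theta{z-x_j}\Big).$$
The number $r_i^\pm$ vanishes exactly when $x\pm e_i$ is not a configuration. By (2.1), the product $\Pi(x)=\prod_{i<j}Q(x_j-x_i)$ satisfies
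$$\Pi(x)\,r_i^+(x)=\Pi(x+e_i)\,r_i^-(x+e_i).\tag{2.3}$$
Partial fractions give
$$Y(z)=1+\theta\sum_j\frac{r_j^+}{z-x_j},\qquad \frac1{Y(z-\theta)}=1-\theta\sum_j\frac{r_j^-}{z-x_j},\qquad \sum_jr_j^\pm=N.\tag{2.4}$$
The last identity is the conservation law. The function $1/Y(z-\theta)$ is the generating function of Heckman–Polychronakos eigenvalues found in [DG, Proposition 3.2].

Let $z=u+\mathrm i\eta$ with $\eta\ge1$. The intervals $(x_j-\theta,x_j]$ are disjoint. If $\mathcal A$ is their union, then $\log Y(z)=\int_{\mathcal A}\frac{dy}{z-y}$. Hence
$$-\pi\le\operatorname{Im}\log Y\le0,\qquad |(\log Y)'|\le\frac\pi\eta,\qquad |\nabla_j\log Y(z)|\le\frac C{|z-x_j|^2}.\tag{2.5}$$
Put $M=|Y|+|Y|^{-1}$. From (2.4) and its imaginary part,
$$M(z)\le2+\frac{2\theta N}\eta,\qquad \sum_j\frac{r_j^++r_j^-}{|z-x_j|^2}\le\frac{CM(z)}\eta.\tag{2.6}$$

### Infinite configurations

Let $h\in\Omega_\rho$. Pairing $j$ with $-j$ shows that the products $r_i^\pm$, truncated to $|j|\le K$, converge as $K\to\infty$. The limit is positive whenever the corresponding move is allowed. By (2.3), $\gamma_\Lambda$ therefore exists.

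The configurations in $\Lambda$ with a given exterior are connected by single moves. Hence a measure on $\Omega_\rho$ is Gibbs if and only if
$$\mathbb E[r_i^+\,G(h+e_i)]=\mathbb E[r_i^-\,G(h)]\tag{2.7}$$
for all $i$ and all measurable functions $G\ge0$ of the gaps.

Comparison with the arithmetic progression $j/\rho$ gives, for each real $u$,
$$\lim_{\eta\to\infty}\lim_{K\to\infty}\sum_{|j|\le K}\log\Big(1+\frac\theta{u+\mathrm i\eta-x_j}\Big)=-\mathrm i\varphi,\qquad \varphi:=\pi\theta\rho\in(0,\pi).\tag{2.8}$$
All these limits are unchanged if we truncate to $|x_j|\le K$ instead.

The measure $\gamma_\Lambda(\cdot\,|h)$ is itself a discrete β-ensemble. Its weight is supported between the two neighbouring exterior particles and satisfies
$$\frac{w(y+1)}{w(y)}=\lim_{K\to\infty}\prod_{j\notin\Lambda,\ |j|\le K}\frac{1+\theta/(y-x_j)}{1-\theta/(y+1-x_j)}.$$
Pairing $j$ with $-j$ once more gives the following fact.

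**(R)** Let $\Lambda=[-n,n']$ with $n$ large and $|n'/n-1|\le\frac1{10}$. Suppose $|x_j-j/\rho|\le2|j|^{2/5}$ for $j\notin\Lambda$. Then on $|y|\le n/(2\rho)$ the logarithm of this ratio is $O(1)$ and its derivative is $O(1/n)$. The constants depend only on $\theta$ and $\rho$.

## 3. The local law and the limit points

Let $A,B:\mathbb R\to[0,K_0]$ be $K_0/N$-Lipschitz functions with
$$K_0^{-1}B\le A\le K_0B,\qquad w_N(y)A(y)=w_N(y+1)B(y).$$
Under (H2) we take $B(y)=\chi(y/N)$ and $A(y)=B(y)e^{\psi_N(y/N)}$. Here $\chi$ is a Lipschitz cutoff supported in $I$ and equal to $1$ near $s_0$. By (2.3),
$$\mathbb E[A(x_j)r_j^+\,G(x+e_j)]=\mathbb E[B(x_j-1)r_j^-\,G(x)].\tag{3.1}$$

Let $u$ be either a constant or $u=x_k+t$, with $k$ and $t$ fixed. For $z=u+\mathrm i\eta$ define
$$S=1+B(u)M(z),\qquad F=A(u)Y(z)+\frac{B(u)}{Y(z)},$$
$$R_\eta=A(u)+B(u)-\theta\sum_{j:\,x_j\ne u}\frac{(A(x_j)-A(u))r_j^+-(B(x_j)-B(u))r_j^-}{z-x_j}.$$
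By (2.4), $|R_\eta|\le C$ for all $\eta\ge0$. The number $R_0$ is real. Considering $|Y|\ge1$ and $|Y|\le1$ separately gives $S\le C(1+|F|)$.

**Lemma 4.** *There are $C$ and $\eta_0\ge2$, depending only on $\theta$ and $K_0$, such that for $\eta_0\le\eta\le N$, all $k$ and all $c\in\mathbb C$,*
$$\mathbb ES^2\le C,\qquad \mathbb E\big(B(x_k)r_k^\pm\big)^2\le C,\qquad \mathbb E|F-c|^2\le C\,\mathbb E|R_\eta-c|^2+C\eta^{-2}.$$

*Proof.* Let $1\le\eta\le N$. Since $B(x_j)\le B(u)+K_0|z-x_j|/N$, (2.4) and (2.6) give
$$\sum_j\frac{B(x_j)(r_j^++r_j^-)}{|z-x_j|^2}\le\frac{CS}\eta.\tag{3.2}$$
Put $f_j(x)=1/(z-x_j)$, remembering that $z$ may depend on $x_k$, and let
$$D=\theta\sum_j\big[A(x_j)r_j^+f_j(x)-B(x_j-1)r_j^-f_j(x-e_j)\big].$$
For every $j$,
$$|B(x_j-1)f_j(x-e_j)-B(x_j)f_j(x)|\le \frac{CB(x_j)}{|z-x_j|^2}+\frac C{N\eta}.$$
So (2.4), (2.5) and (3.2) yield
$$D=F-R_\eta+O(S/\eta).\tag{3.3}$$

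By (3.1), $\mathbb E[DG]=-\theta\sum_j\mathbb E[A(x_j)r_j^+f_j\nabla_jG]$. We apply this with $G=\overline{F-c}$.

If moving particle $j$ does not move $u$, then $|\nabla_jF|\le CS/|z-x_j|^2$. If $u=x_k+t$, then
$$|\nabla_kF|\le CB(u)M/\eta+CM/N\le CS/\eta.$$
Put $b=B(x_k)r_k^+$ if $u=x_k+t$, and $b=0$ if $u$ is constant. Using (3.2) and $|f_j|\le1/\eta$, we get $|\mathbb E[DG]|\le C\eta^{-2}\mathbb E[S^2+bS]$. With (3.3) and Cauchy–Schwarz this gives
$$\mathbb E|F-c|^2\le C\,\mathbb E|R_\eta-c|^2+C\eta^{-2}\mathbb E[S^2+bS].\tag{3.4}$$
Taking $c=0$ gives $\mathbb ES^2\le C+C\eta^{-2}\mathbb E[S^2+bS]$. All these variables are bounded for fixed $N$.

First take $u=x_k$. Then $B(x_k)r_k^\pm\le C\eta S$ by (3.2). For $\eta$ larger than a constant we can absorb the last term, and so $\mathbb ES^2\le C$. Using one fixed such $\eta$ proves the second claim.

Thus $\mathbb Eb^2\le C$. After enlarging $\eta_0$, we obtain $\mathbb ES^2\le C$ for every choice of $u$. The third claim follows from (3.4). ∎

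For the rest of this section assume the hypotheses of Theorem 2. Let the *root* $o_N$ be $x_{k_N}$ in case (a) and $u_N$ in case (b). Since $\rho>0$, (H1) gives $o_N/N\to s_0$ in probability. Choose $\varepsilon_N\to0$ so that $\mathcal G_N=\{|o_N/N-s_0|\le\varepsilon_N\}$ has probability tending to one.

Pass to a subsequence along which $\psi_N\to\psi$ locally uniformly. Put $\alpha=e^{\psi(s_0)}$ and
$$\mathcal L_N(\zeta)=\log Y(o_N+\zeta)+\tfrac12\log\alpha+\mathrm i\varphi .$$

**Proposition 5.** *For all $t\in\mathbb R$ and $\eta\ge\eta_0$,*
$$\limsup_N\|1_{\mathcal G_N}\mathcal L_N(t+\mathrm i\eta)\|_2\le C/\eta.$$

*Proof.* Take $u=o_N+t$. By Cauchy–Schwarz, (2.4) and (2.6),
$$|R_\eta-R_0|\le\frac CN\sum_j\frac{\eta\,(r_j^++r_j^-)}{|z-x_j|}\le C\sqrt{\eta M/N}.$$
On $\mathcal G_N$ we have $B(u)=1$ for large $N$. Hence
$$\mathbb E|R_\eta-R_0|^2\le C\eta/N+o(1),\qquad \eta_0\le\eta\le N.\tag{3.5}$$

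By (H1), $Y(N\zeta)\to\exp\big(\theta\int\frac{\varrho(s)ds}{\zeta-s}\big)$ in probability when $\operatorname{Im}\zeta>0$. By (2.4), the probability measures $\frac1N\sum_jr_j^\pm\delta_{x_j/N}$ therefore have deterministic vague limits in probability. So for fixed $\delta\in(0,1]$, $R_{\delta N}$ converges in $L^2$ to a constant. Letting $\delta\to0$ in (3.5) shows that $R_0$ converges in $L^2$ to a constant $c$, which is real. Lemma 4 now gives
$$\mathbb E|F-c|^2\le C\eta^{-2}+C\eta/N+o(1).\tag{3.6}$$

To find $c$, take $\eta=\delta N$ and put
$$y_\delta=\sqrt\alpha\exp\Big(\theta\int\frac{\varrho(s)ds}{s_0+\mathrm i\delta-s}\Big).$$
By (3.6), $y_\delta+1/y_\delta\to c/\sqrt\alpha$ as $\delta\to0$. At the Lebesgue point $s_0$ we have $\arg y_\delta\to-\varphi$. Since $c$ is real and $\sin\varphi\ne0$, this forces $|y_\delta|\to1$. Thus $c=2\sqrt\alpha\cos\varphi$.

On $\mathcal G_N$ we have $F=2\sqrt\alpha\cosh(\mathcal L_N-\mathrm i\varphi)+o(1)S$. In the strip $-\pi\le\operatorname{Im}\ell\le0$, the function $\cosh\ell-\cos\varphi$ has only the simple zero $-\mathrm i\varphi$ and grows exponentially at infinity. Hence $|\ell+\mathrm i\varphi|\le C|\cosh\ell-\cos\varphi|$ there. Now apply (3.6) with $\eta$ fixed. ∎

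The point processes $\Xi_N=\{x_j-o_N\}$ have spacings at least $\theta$, so they are tight. Pass to a further subsequence along which $\Xi_N\to\Xi$ in law.

**Proposition 6.** *The configuration $\Xi$ is almost surely bi-infinite, with heights in $\Omega_\rho$. Jointly with $\Xi_N\to\Xi$, the marks $A(x_i)r_i^+$ and $B(x_i-1)r_i^-$ converge in law to $\sqrt\alpha\,r_i^\pm(\Xi)$.*

*In case (a), the gaps seen from the root converge in law to a Gibbs measure on $\Omega_\rho$. In case (b), for all measurable $G\ge0$,*
$$\mathbb E\sum_ir_i^+\,G(x_i+1,\Xi+e_i)=\mathbb E\sum_ir_i^-\,G(x_i,\Xi).\tag{3.7}$$

*Proof. Rigidity.* Let $n_N(L)$ count the particles between $o_N$ and $o_N+L$. For $L\ge\eta_0$, the integral formula for $\log Y$ gives
$$\int_0^L\operatorname{Im}\mathcal L_N(t+\mathrm i\eta_0)\,dt=\pi\theta\big(\rho L-n_N(L)\big)+O(\log L).$$
Move the contour to the other three sides of the rectangle $[0,L]\times[\eta_0,L]$. By Lemma 4 the norms in Proposition 5 are bounded uniformly on this contour for large $N$. So
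$$\limsup_N\|1_{\mathcal G_N}(n_N(L)-\rho L)\|_2\le C\log L.$$
Negative $L$ is handled in the same way. The counting function of $\Xi$ thus satisfies $\mathbb E(n(L)-\rho|L|)^2\le C\log^2|L|$.

Apply Borel–Cantelli along $L=\pm q^{3/2}$, $q\in\mathbb N$, and use monotonicity in between. This gives $n(L)=\rho|L|+O(|L|^{3/8})$ almost surely. The spacings of $\Xi$ lie in the discrete set $\theta+\mathbb Z_{\ge0}$. This proves the first claim, and the convergence of the gaps in case (a).

*Distant particles.* Let
$$T_{N,K}=\tfrac12\log\alpha+\theta\sum_{|x_j-o_N|>K}\frac1{o_N-x_j}.$$
Since the spacings are at least $\theta$,
$$\mathcal L_N(\mathrm i\eta)=\mathrm i\varphi+\sum_{|x_j-o_N|\le K}\log\Big(1+\frac\theta{o_N+\mathrm i\eta-x_j}\Big)+T_{N,K}+O(\eta/K).$$
Let $N\to\infty$, then $K\to\infty$ through values for which $\pm K\notin\Xi$ almost surely, and then $\eta\to\infty$. Proposition 5 and (2.8) show that
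$$\lim_K\limsup_N\mathbb P(|T_{N,K}|>\varepsilon)=0\quad\text{for every }\varepsilon>0.$$
For $x_i$ within a bounded distance of the root,
$$\alpha^{\pm1/2}r_i^\pm=e^{\pm T_{N,K}+O(1/K)}\prod_{j\ne i,\ |x_j-o_N|\le K}\Big(1\pm\frac\theta{x_i-x_j}\Big).$$
This proves the convergence of the marks.

*Balance.* In case (a), the marks of particle $k_N+i$ are bounded in $L^2$ by Lemma 4. In case (b), the sum of the marks in a bounded window is bounded in $L^2$ by (3.2) and Lemma 4.

We may therefore pass to the limit in (3.1). In case (a) we use indicators of finite gap patterns. In case (b) we multiply such an indicator, centred at particle $j$, by a continuous compactly supported function of $x_j-u_N$, and sum over $j$. These test functions determine the measures on the two sides of (2.7) and (3.7). ∎

## 4. Delocalization

Let $\mu$ be any Gibbs measure on $\Omega_\rho$, and put $v_i=r_i^+-r_i^-$.

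**Lemma 7.** *For every $j\in\mathbb Z$ and $\varepsilon>0$ there is a finitely supported $f:\mathbb Z\to\mathbb R$ with $f_j=1$ and $\|\sum_if_iv_i\|_{L^2(\mu)}<\varepsilon$.*

*Proof. Second moments.* Take $\Lambda=[-n,n]$ and choose the origin so that $x_{n+1}=(n+1)/\rho$. The condition in (R) depends only on the exterior, and almost surely it holds for all large $n$. When it holds, apply Lemma 4 to $\gamma_\Lambda(\cdot\,|h)$ with a cutoff equal to $1$ on $|y|\le n/(4\rho)$. Fatou's lemma gives $\mathbb E(r_0^\pm)^2\le C(\theta,\rho)$. Translates of $\mu$ are Gibbs, so the same bound holds at every site.

By (2.7), for $G\in L^2(\mu)$,
$$\mathbb E[v_jG]=-\mathbb E[r_j^+\nabla_jG].\tag{4.1}$$

*Covariances.* Put $c_{ij}=\mathbb E[v_iv_j]$. When $|x_i-x_j|$ is large, the definition of $r_i^\pm$ gives
$$|\nabla_jr_i^\pm|\le Cr_i^\pm/(x_i-x_j)^2.$$
So (4.1) and the moment bound give $|c_{ij}|\le C/(i-j)^2$ for all $i\ne j$.

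We claim that $\sum_i\nabla_jr_i^\pm=0$ whenever $g_j>0$. For the configuration truncated to $[-K,K]$ this is the conservation law in (2.4). By (2.6), the terms with $|x_i-x_j|>\eta$ contribute at most $CM_K(x_j+\mathrm i\eta)/\eta$, where $M_K$ refers to the truncated configuration. By (2.8), this bound tends to zero as $K\to\infty$ and then $\eta\to\infty$. The claim follows.

By (4.1) and Fubini, $\sum_ic_{ij}=0$. Consequently
$$\mathbb E\Big(\sum_if_iv_i\Big)^2=-\frac12\sum_{i,l}c_{il}(f_i-f_l)^2\le C\sum_{i\ne l}\frac{(f_i-f_l)^2}{(i-l)^2}\le C'\int_{-\pi}^\pi|t|\,|\hat f(t)|^2dt .$$

*Choice of $f$.* Take $\hat f(t)=\pi/(|t|\log(\pi/\delta))$ on $\delta<|t|<\pi$, and zero elsewhere. Then $f_0=1$, and the last integral equals $2\pi^2/\log(\pi/\delta)$. The integral is continuous on $\ell^2$, so we may truncate $f$ to finite support. Finally, translate $f$ by $j$. ∎

Let $p_{n,i}(h)=\max_\kappa\gamma_{[-n,n]}(\omega_i=\kappa\,|\,h)$.

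**Proposition 8.** *(i) For each $i$, $\mathbb E_\mu\,p_{n,i}\to0$ as $n\to\infty$.*

*(ii) Under the hypotheses of Theorem 2(a), $\max_\kappa\mathbb P_N(h_{k_N}=\kappa)\to0$.*

*Proof.* (i) Normalize $h_{n+1}=0$. Let $\kappa_n$ be the least maximizer in $p_{n,i}$; it is a function of the exterior. Fix $j$, take $f$ from Lemma 7, and let $[-n,n]$ contain its support. Apply (4.1) to $G=1\{h_j>\kappa_n\}$:
$$\mathbb E\big[r_j^+1\{h_j=\kappa_n\}\big]=-\mathbb E\Big[G\sum_lf_lv_l\Big]<\varepsilon .$$
Since $r_j^+>0$ on $\{g_j>0\}$, it follows that $\mu(h_j=\kappa_n,\ g_j>0)\to0$. Also
$$\mu(h_i=\kappa_n)\le\sum_{j=i}^{i+J}\mu(h_j=\kappa_n,\ g_j>0)+\mu(g_i=\dots=g_{i+J}=0).$$
Let $n\to\infty$ and then $J\to\infty$. The last term tends to zero because $m>0$.

(ii) It suffices to work along a subsequence as in Proposition 6. Index the particles relative to $k_N$, let $\kappa_N$ be a maximizer, and take $f$ from Lemma 7 for the limit measure. By (3.1),
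$$\mathbb E\big[A(x_j)r_j^+1\{h_j=\kappa_N\}\big]\le\mathbb E\Big|\sum_lf_l\big(A(x_l)r_l^+-B(x_l-1)r_l^-\big)\Big|.$$
The right side tends to $\sqrt\alpha\,\mathbb E|\sum_l f_lv_l|<\sqrt\alpha\,\varepsilon$. Conclude as in (i), using the joint convergence of marks and gaps. ∎

## 5. Two couplings

Call a real function $\xi$ of nondecreasing sequences a *level function* if
$$\xi(\omega\wedge\omega')=\min(\xi(\omega),\xi(\omega')),\qquad \xi(\omega\vee\omega')=\max(\xi(\omega),\xi(\omega')).$$
Examples are $\omega_i$, and the number of particles in $\Lambda$ lying to the right of a given point.

**Lemma 9.** *Let $h,\tilde h\in\Omega_\rho$ satisfy $h\le\tilde h$ outside $\Lambda$. Put $\nu=\gamma_\Lambda(\cdot\,|h)$ and $\tilde\nu=\gamma_\Lambda(\cdot\,|\tilde h)$. There is a coupling of $\nu$ and $\tilde\nu$ with $\omega\le\tilde\omega$ such that, for every level function $\xi$,*
$$\mathbb P\big(\xi(\omega)\ne\xi(\tilde\omega)\big)=\mathbb E_{\nu\otimes\tilde\nu}\operatorname{sgn}\big(\xi(\tilde\omega)-\xi(\omega)\big).$$

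Note that the right side is computed from independent samples.

*Proof.* By (2.2), each factor $Q(\omega_j-\omega_i+\theta(j-i))1\{\omega_j\ge\omega_i\}$ is log-concave in $\omega_j-\omega_i$. Hence
$$\nu(\omega\wedge\tilde\omega)\,\tilde\nu(\omega\vee\tilde\omega)\ge\nu(\omega)\,\tilde\nu(\tilde\omega).\tag{5.1}$$

Under $\nu\otimes\tilde\nu$, condition on the restrictions $\omega^-,\omega^+$ of $\omega\wedge\tilde\omega$ and $\omega\vee\tilde\omega$ to $\Lambda$. For $T\subset\{i:\omega_i^-<\omega_i^+\}$, let $\omega_T$ equal $\omega^+$ on $T$ and $\omega^-$ elsewhere. The conditional laws of $\tilde\omega$ and $\omega$ are respectively
$$\tilde p(T)\propto\tilde\nu(\omega_T)\nu(\omega_{T^c}),\qquad p(T)=\tilde p(T^c).$$
Two applications of (5.1) give $\tilde p(T\cup T')\,p(T\cap T')\ge\tilde p(T)\,p(T')$. By Holley's inequality, this condition implies that $\tilde p$ stochastically dominates $p$. No strict positivity is needed, by the four functions theorem [AD]. Couple $p$ and $\tilde p$ monotonically.

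Under the conditioned product measure, $\{\xi(\omega),\xi(\tilde\omega)\}=\{\xi(\omega^-),\xi(\omega^+)\}$. If these two values agree, both sides of the claimed identity vanish conditionally. Otherwise both sides equal $\tilde p(\xi=\xi(\omega^+))-p(\xi=\xi(\omega^+))$. Now average over $\omega^\pm$. ∎

Let $\operatorname{Ent}$ denote Shannon entropy.

**Lemma 10.** *Any two finitely supported laws on $\mathbb Z^d$ have a coupling $(X,\tilde X)$ such that $s=X+\tilde X$ satisfies*
$$\operatorname{Ent}\lfloor s/2\rfloor+\operatorname{Ent}\lceil s/2\rceil\ge\operatorname{Ent}X+\operatorname{Ent}\tilde X .$$

*Proof.* Let $d=1$ and use the quantile coupling. Its support is a chain in $\mathbb Z^2$, so $s$ determines $(X,\tilde X)$. Put $q_k=\mathbb P(s=k)$ and
$$\phi(a,b)=(a+b)\log(a+b)-a\log a-b\log b.$$
This function is nonnegative, increasing in each variable, and zero when $ab=0$. Merging atoms $a_1,\dots,a_r$ lowers entropy by
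$$\sum_l\phi(a_1+\dots+a_l,a_{l+1})\ge\sum_l\phi(a_l,a_{l+1}).$$

Passing from $s$ to $\lfloor s/2\rfloor$ and to $\lceil s/2\rceil$ loses exactly $\sum_k\phi(q_k,q_{k+1})$ in total. If $q_kq_{k+1}>0$, then $k$ and $k+1$ are consecutive elements of a fibre of $X$ or of $\tilde X$. So passing from $s$ to $X$ and to $\tilde X$ loses at least as much.

For $d>1$, couple the conditional laws of $X_i$ given $X_{<i}$ and of $\tilde X_i$ given $\tilde X_{<i}$ by quantiles, successively in $i$. Apply the case $d=1$ conditionally on $(X_{<i},\tilde X_{<i})$ and sum over $i$. The right sides add up to $\operatorname{Ent}X+\operatorname{Ent}\tilde X$. The left sides add up to at most $\operatorname{Ent}\lfloor s/2\rfloor+\operatorname{Ent}\lceil s/2\rceil$, because conditioning lowers entropy. ∎

## 6. Uniqueness: proofs of Theorems 1 and 2(a)

### Step 1. Every Gibbs measure is stationary

Sample $h$ from a Gibbs measure $\mu$, and obtain $h'$ by resampling on $[-n,n]$. Put $\tilde h_i=h'_{i+1}$ and $\Lambda'=[-n,n-1]$.

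Condition on the common exterior, on $h_n$ and on $h'_{-n}$. Then $h$ and $\tilde h$ are independent, with laws $\gamma_{\Lambda'}(\cdot\,|h)$ and $\gamma_{\Lambda'}(\cdot\,|\tilde h)$. Moreover $h\le\tilde h$ outside $\Lambda'$.

Lemma 9 therefore couples $\mu$ with its shift so that the heights at $i$ differ with probability $\mathbb E\operatorname{sgn}(h'_{i+1}-h_i)$. By symmetry $\mathbb E\operatorname{sgn}(h'_i-h_i)=0$. So this probability is at most
$$2\,\mathbb P(0\le h_i-h_i'\le g_i')\le2\mu(g_i>J)+2(J+1)\,\mathbb E_\mu p_{n,i}.$$
Let $n\to\infty$ and then $J\to\infty$. Proposition 8(i) shows that $\mu$ and its shift have the same finite-dimensional distributions.

### Step 2. Two Gibbs measures can be coupled so that $h\le\tilde h\le h+1$

Let $\mu,\tilde\mu$ be Gibbs measures on $\Omega_\rho$. For two height functions $h,\tilde h$ and $i<j$, let $y=x_j-x_i$ and $\tilde y=\tilde x_j-\tilde x_i$. Let $y^\pm\in y+\mathbb Z$ have sum $y+\tilde y$ and differ by at most $1$. Define
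$$\Theta_{ij}(h,\tilde h)=U(y)+U(\tilde y)-U(y^-)-U(y^+).$$
With $d=\tilde h-h$, (2.2) gives
$$0\le\Theta_{ij}\le C\frac{(d_i-d_j)^2}{(i-j)^2},\qquad \Theta_{ij}=0\iff|d_i-d_j|\le1.\tag{6.1}$$

Let $\Lambda=[-n,n]$ and $\ell=n^{2/5}$. Normalize $h_{n+1}=\tilde h_{n+1}=\lfloor m(n+1)\rfloor$. The event
$$E_n=\{|h_j-mj|\le\max(n,|j|)^{2/5}\text{ for all }j\}$$
has probability tending to one under both measures. Condition both measures on $E_n$. Sample the two exteriors independently, and couple the conditional laws of the interiors by Lemma 10.

The interior law of $h$ is $\gamma_\Lambda(\cdot\,|h)$ conditioned on $E_n$. Its relative entropy with respect to $\gamma_\Lambda(\cdot\,|h)$ is $-\log\gamma_\Lambda(E_n|h)$. The mean of this quantity is at most $1/(e\,\mu(E_n))$, which is at most $1$ for large $n$. The same holds for $\tilde h$.

*A competing pair.* Put $s=h+\tilde h$, $b=h_{-n-1}$ and $\tilde b=\tilde h_{-n-1}$. For $i\in\Lambda$ set
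$$h_i^*=\operatorname{median}\{b,\lfloor s_i/2\rfloor,s_i-\tilde b\},\qquad \tilde h_i^*=s_i-h_i^*=\operatorname{median}\{\tilde b,\lceil s_i/2\rceil,s_i-b\}.$$
Leave the exteriors unchanged. Both medians are nondecreasing in $s_i$, and they reproduce the exterior values at $i=\pm(n+1)$. So $h^*$ and $\tilde h^*$ are nondecreasing.

Since $m>0$, they equal $\lfloor s/2\rfloor$ and $\lceil s/2\rceil$ on $\Lambda^\circ=[-n+C\ell,n]$. For all $j$ we have $|\tilde h^*_j-h^*_j|\le2\max(n,|j|)^{2/5}$.

*Entropy.* There are $O(\ell)$ sites in $\Lambda\setminus\Lambda^\circ$, each with $O(n)$ possible values. Given the exteriors, Lemma 10 therefore yields
$$\operatorname{Ent}h^*+\operatorname{Ent}\tilde h^*\ge\operatorname{Ent}h+\operatorname{Ent}\tilde h-C\ell\log n .$$

*Energy.* Let $\sum'$ denote summation over pairs $i<j$ meeting $\Lambda$. Since $h^*+\tilde h^*=h+\tilde h$, the total $U$-energy of $(h,\tilde h)$ minus that of $(h^*,\tilde h^*)$ equals
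$$\sum\nolimits'\Theta_{ij}(h,\tilde h)-\sum\nolimits'\Theta_{ij}(h^*,\tilde h^*).$$
Both series converge by (6.1).

In the second series, pairs inside $\Lambda^\circ$ contribute zero. The number of other pairs at distance $t$ is at most $C\min(t+\ell,n)$. For $t\le\ell$ each contributes $O(\log n)$, by (2.2). For $t>\ell$ we use (6.1). Thus
$$\sum\nolimits'\Theta_{ij}(h^*,\tilde h^*)\le C\ell^2\log n+C\sum_{\ell<t\le n}\frac{\ell^2}t+Cn\sum_{t>n}t^{-6/5}\le Cn^{4/5}\log n.$$

*Comparison.* For a law on interiors with a given exterior, entropy minus mean energy equals a constant minus its relative entropy with respect to $\gamma_\Lambda$. Relative entropy is nonnegative for the starred laws, and has mean at most $1$ for the unstarred ones. Averaging over the exteriors, we get
$$\mathbb E\sum\nolimits'\Theta_{ij}(h,\tilde h)\le Cn^{4/5}\log n=o(n).$$

Shift both gap sequences by the same uniform random index in $\Lambda$. By Step 1, the two marginals converge to $\mu$ and $\tilde\mu$ in total variation. The couplings are therefore tight.

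Each $\Theta_{ij}$ is a nonnegative function of finitely many gaps. So in any limit coupling $\Theta_{ij}=0$ almost surely, for all $i<j$. By (6.1), $|d_i-d_j|\le1$ for all $i,j$. Adding an integer to $\tilde h$ gives $h\le\tilde h\le h+1$.

### Step 3. The two measures are equal

Take $(h,\tilde h)$ from Step 2, and resample both on $\Lambda=[-n,n]$ using the coupling of Lemma 9. The marginal laws of the gaps remain $\mu$ and $\tilde\mu$.

Lemma 9 also shows that $\gamma_\Lambda(\cdot\,|\tilde h)$ is stochastically dominated by $\gamma_\Lambda(\cdot\,|h+1)$. Let $\omega,\omega'$ be independent samples from $\gamma_\Lambda(\cdot\,|h)$. The resampled heights at $i$ then differ with probability at most
$$\mathbb E\operatorname{sgn}(\omega_i'+1-\omega_i)=\mathbb P(\omega_i-\omega_i'\in\{0,1\})\le2\,\mathbb E_\mu p_{n,i}.$$
This tends to zero by Proposition 8(i). Hence $\mu=\tilde\mu$.

Existence follows from Proposition 6 applied to the ensembles of Section 8.1, which realize every $\rho\in(0,1/\theta)$. The reflection $h_j\mapsto-h_{-j}$ and conditioning on a tail event both preserve the Gibbs property. Uniqueness therefore gives reflection invariance and tail triviality. This proves Theorem 1.

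Theorem 2(a) follows, since Proposition 6 identifies every subsequential limit as $\mu_{\theta,\rho}$. ∎

## 7. Fixed position: proof of Theorem 2(b)

Let $\Xi\subset\mathbb G$ be a subsequential limit as in Proposition 6. We first show that it is stationary.

Let $\Lambda$ index the particles of $\Xi$ in $(-L,L)$ other than the first and the last. Condition on $|\Lambda|$ and on the positions of all the remaining particles. Moves inside $\Lambda$ preserve these data. So by (3.7) the conditional law is $\nu_L=\gamma_\Lambda(\cdot\,|\Xi)$.

By (R), the ensembles $\nu_L$ almost surely satisfy (H2) near $s_0=0$. The rescaled empirical measure of the particles in $\Lambda$ converges almost surely to the density $\rho$ on $[-\frac1{2\rho},\frac1{2\rho}]$. Hence, along a deterministic subsequence $L\to\infty$, the ensembles $\nu_L$ almost surely satisfy (H1) as well.

Fix $y\in\mathbb R$ and let $\xi_y=\#\{i\in\Lambda:x_i>y\}$. We claim that along this subsequence
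$$q_{L,y}:=\mathbb E\max_\kappa\nu_L(\xi_y=\kappa)\longrightarrow0.\tag{7.1}$$
By (H1) it suffices to consider $\kappa$ with $\kappa/|\Lambda|\to\frac12$. The event $\{\xi_y=\kappa\}$ is then $\{x_k\le y<x_{k+1}\}$ for an index $k$ as in Theorem 2(a). Its probability is at most
$$\nu_L(g_k>J)+(J+\theta+1)\max_{\kappa'}\nu_L(h_k=\kappa').$$
Tightness of $g_k$, Proposition 8(ii) and bounded convergence prove (7.1).

Now apply Lemma 9 to the level functions $\xi_y$ in two ways.

* Compare the exterior with the same exterior raised by $1$. This couples $\Xi$ with $\Xi+1$.
* Use the construction of Step 1 in Section 6. There $\tilde x_i=x'_{i+1}-\theta$, so this couples $\Xi$ with $\Xi-\theta$.

In both cases, the argument of the sign in Lemma 9 differs by a bounded amount from $\xi_y(\omega')-\xi_y(\omega)$, where $\omega,\omega'$ are independent samples of $\nu_L$. The probability of disagreement is therefore at most $Cq_{L,y}$.

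With probability tending to one, the differences of these counts are the numbers of points in the corresponding fixed intervals. So $\Xi$, $\Xi+1$ and $\Xi-\theta$ have the same law. By continuity of translations, $\Xi$ is $\mathbb G$-stationary.

The Palm distribution $\mu^0$ of $\Xi$ is given by
$$\mu^0(G)\propto\mathbb E\sum_i\vartheta(x_i)\,G\big((g_{i+j})_j\big),$$
where $\vartheta\ge0$ is any function with Haar integral one. The function $\vartheta(\cdot+1)$ has the same integral, so (3.7) gives (2.7) for $\mu^0$ at site $0$.

We use two standard facts about a stationary, almost surely nonempty point process of finite intensity. Its Palm distribution is invariant under shifts of the index, and it determines the process. The first fact shows that $\mu^0$ is Gibbs on $\Omega_\rho$, so $\mu^0=\mu_{\theta,\rho}$. The second gives $\Xi=\Xi_{\theta,\rho}$ in law. ∎

## 8. The Jack–Plancherel measure: proof of Theorem 3

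### 8.1 Poissonized partitions

Deleting a first column of length $l$ leaves all other arms and legs unchanged. The factors of that column in the denominator of $\mathsf J_n$ multiply to at least $c^l\,l!^2$. Hence
$$\mathsf J_n(\lambda_1'=l)\le(Cn)^l/l!^2.$$
Take $N=\lceil\kappa\sqrt{\theta n}\rceil$ with $\kappa>2/\theta$ a large constant. Then $\lambda_1'<N$ with probability tending to one, uniformly over sizes at most $2n$.

For $\lambda_1'\le N$ put $\ell_i=\lambda_i+\theta(N-i)$. Multiplying along rows gives
$$\prod_\square(a+\theta l+\theta)(a+\theta l+1)=\prod_i\frac{\Gamma(\ell_i+1)\Gamma(\ell_i+\theta)}{\Gamma(\theta)}\prod_{i<j}Q(\ell_i-\ell_j)^{-1}.$$
Fix $\tau\in\mathbb R$, let $|\lambda|$ be Poisson with mean $n_\tau=ne^{\tau/\sqrt n}$, and condition on $\lambda'_1\le N$. Then $\ell_N<\dots<\ell_1$ is a discrete β-ensemble with
$$w_N(y)=\frac{(\theta n_\tau)^y}{\Gamma(y+1)\Gamma(y+\theta)}\,1_{y\ge0}.$$
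It satisfies (H2) on every relatively compact subinterval of $(0,\infty)$.

Dołęga and Féray [DF] proved that the diagram, with rows scaled by $1/\sqrt{\theta n}$ and columns by $\sqrt{\theta/n}$, converges in probability to the Vershik–Kerov–Logan–Shepp shape. In our coordinates this gives (H1) with $\varrho(s)=\rho(\kappa(s-\theta))$ for $s>0$. Here $\rho(\cdot)$ is extended by $1/\theta$ to the left of $-2$ and by $0$ to the right of $2$.

So Theorem 2 applies at $s_0=\theta+t/\kappa$. Together with reflection invariance, it proves the Poissonized version of Theorem 3 for every $\tau$.

### 8.2 Fixed size

Let $0\le\Phi\le1$ be a local test function. In case (a) it is a function of finitely many gaps. In case (b) it is $\exp(-\sum_i f(\lambda_i-\theta i-u_n))$, with $f\ge0$ continuous and compactly supported. Let $\bar\Phi$ be its claimed limiting mean.

Under the Poissonized measure of mean $n$, put $X=(|\lambda|-n)/\sqrt n$. Changing the mean to $n_\tau$ tilts this measure by $e^{\tau X}$. Section 8.1 therefore gives
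$$\mathbb E[\Phi e^{\tau X}]\to\bar\Phi e^{\tau^2/2}\qquad\text{for every }\tau\in\mathbb R.$$
By the continuity theorem for Laplace transforms,
$$\mathbb E[\Phi\mid0\le X\le\varepsilon]\to\bar\Phi\qquad\text{for each }\varepsilon\in(0,1].\tag{8.1}$$

It remains to compare the sizes in $W=[n,n+\varepsilon\sqrt n]$. Kerov's growth chain [K] carries $\mathsf J_k$ to $\mathsf J_{k+1}$. When $\lambda_1'<N$, it adds a box to row $i$ with probability
$$\operatorname{Res}_{z=\ell_i}\frac{Y(z)}{z+\theta}=\frac{\theta r_i^+}{\ell_i+\theta}.$$

Let $Z=\sum_iB(\ell_i)r_i^+$, summed over the rows whose growth can change $\Phi$. In case (a) these are boundedly many fixed rows. In case (b) they are the particles in a bounded window. By Lemma 4 and (3.2), $Z1\{\lambda_1'<N\}$ is bounded in $L^2$ under the Poissonized measure.

With probability $1-o(1)$, throughout the times $W$ we have $\lambda_1'<N$, and the relevant particles lie in the interval around $Ns_0$ where $B=1$. Indeed, this holds at both endpoints of $W$, and the chain is increasing.

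Each size in $W$ has Poisson probability at least $c/\sqrt n$. So the probability that $\Phi$ changes during $W$ is at most
$$o(1)+\frac CN\sum_{k\in W}\mathbb E_{\mathsf J_k}[Z;\ \lambda_1'<N]\le o(1)+C\,\mathbb E[Z;\ \lambda_1'<N,\ 0\le X\le\varepsilon]\le o(1)+C\sqrt\varepsilon .$$
Together with (8.1), this gives $\limsup_n|\mathbb E_{\mathsf J_n}\Phi-\bar\Phi|\le C\sqrt\varepsilon$. Let $\varepsilon\to0$. ∎
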